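\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathfrak F}
\newcommand{\A}{\mathfrak A}
\newcommand{\g}{\mathfrak g}
\newcommand{\kk}{\mathfrak k}
\newcommand{\mm}{\mathfrak m}
\newcommand{\dG}{{\rm d}\Gamma}
\newcommand{\Go}{\Gamma_{\rm out}}
\newcommand{\Gh}{\Gamma_{\rm hi}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Tr}{Tr}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{corr}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Asymptotic completeness in quantum electrodynamics\\ of relativistic bound states with cutoffs}
\author{Claude}
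\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study relativistic electrons and positrons in a Coulomb potential, coupled to each other and to massless photons through smooth cutoff functions. Any subcritical infrared singularity of the photon coupling is allowed, and all the Dirac--Coulomb levels may take part in the interaction.

We prove that the Hamiltonian is asymptotically complete, at all energies and for all values of the coupling constants. We also prove that its eigenvalues have finite multiplicity and can accumulate only from below.
\end{abstract}

\section{Introduction}

In \cite{BDG}, Barbaroux, Dimassi and Guillot introduced a Hamiltonian with cutoffs for electrons and positrons in the field of a nucleus. It is written in the Furry picture, and it contains the coupling of the current to transversal photons as well as the Coulomb energy of the charge density. For small coupling constants they established self-adjointness and the existence of a ground state.

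In this article we determine the long-time behaviour of every state of that model. We prove asymptotic completeness: each state is a superposition of states which, as $t\to\pm\infty$, consist of a bound state and finitely many free photons, electrons and positrons. The coupling constants are arbitrary. So is the energy, so that ionization, pair creation and annihilation are included. The photon kernels may behave like $|k|^\mu$ at $k=0$ for any $\mu>-\frac12$. This is the range allowed by the infrared condition of \cite{BDG}, and the theorem is false for $\mu=-\frac12$.

For massive bosons, asymptotic completeness was proved by Derezi\'nski and G\'erard \cite{DG}. Fr\"ohlich, Griesemer and Schlein \cite{FGS} treated Rayleigh scattering when the soft photons are decoupled. Fermion fields were treated by Ammari \cite{Am}, and together with massive bosons by Alvarez and Faupin \cite{AF}.

For massless bosons the obstacle is the possible emission of infinitely many soft quanta. Arai \cite{Ar} and Spohn \cite{Sp} dealt with harmonic and nearly harmonic oscillators, and G\'erard \cite{Ge} obtained partial results for confined systems. Faupin and Sigal \cite{FS} proved completeness at small coupling and below the ionization threshold, assuming a bound on the photon number that is uniform in time. Griesemer and Ku{\ss}maul \cite{GK} have announced a weaker assumption which is necessary and sufficient. The bound has been verified for the weakly coupled spin-boson model under a Fermi golden rule condition \cite{DK}, which gives completeness for that model \cite{DGK,FS}. Spectral results at arbitrary coupling for confined systems can be found in \cite{GGM,Mo}.

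For QED with cutoffs and a free Dirac operator, Takaesu constructed the asymptotic fields \cite{T1} and proved the existence of a ground state at all couplings \cite{T2}. We know of no published completeness theorem for a model containing both a quantized Dirac field and massless photons.

Our proof uses no Mourre estimate, no golden rule and no uniform bound on the photon number. We show that the quanta which have gone beyond a large distance have a small total effect on the later evolution. Hence it is enough to find the system close to a bound state at a single time, and a time average provides such times. The Coulomb potential creates a second difficulty: its levels accumulate, and electrons could drift through them forever without escaping. We exclude this by showing that a highly excited electron places the energy strictly below a threshold.

Several ingredients come from earlier work. The adjunction of negative frequencies is due to Jak\v si\'c and Pillet \cite{JP} and was used in scattering theory in \cite{Ge}. The splitting into incoming and outgoing parts follows Lax and Phillips \cite{LP} and Enss \cite{En}. Local compactness of reduced density matrices appears in \cite{DGK}, and induction on the energy in \cite{DG,FGS}.

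We do not remove the cutoffs. Our kernels are more regular than the square integrable ones of \cite{BDG}, and in the fermion variables they vanish at the ionization threshold. Kernels without this infrared cutoff for the fermions are not covered.

\section{The quantized fields and the Hamiltonian}

\subsection{The Fock space for electrons and positrons}

We set $\hbar=c=1$ and write $m$ for the electron mass. For $1\le Z\le118$ the Dirac--Coulomb operator has absolutely continuous spectrum $(-\infty,-m]\cup[m,\infty)$ and eigenvalues
\[
0<E_1\le E_2\le\dots<m,\qquad \delta_j:=m-E_j\to0,
\]
repeated according to multiplicity \cite{Th}. In the Furry picture the one-particle space is
\[
\ell^2(\N)\oplus L^2((m,\infty);\g_c).
\]
Here the variable $\omega\in(m,\infty)$ is the energy, and the Hilbert space $\g_c$ carries the angular quantum numbers and the sign of the charge. The one-particle Hamiltonian $h$ is multiplication by $E_j$ on the first summand and by $\omega$ on the second.

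Let $\F_D$ be the antisymmetric Fock space over this space and $N_D$ its number operator. The operators $b(u)$ and $b^*(u)$, collectively $b^\sharp(u)$, have norm $\|u\|$. We write $b_j$ for the annihilation operator of the $j$-th level. The \emph{parity} of a vector or of an operator refers to $(-1)^{N_D}$.

\subsection{The Fock space for photons}

We identify $L^2(\R^3;\C^2)$ with $L^2((0,\infty);\g_{ph})$, where $\g_{ph}=L^2(S^2;\C^2)$, by $f\mapsto\omega f(\omega\,\cdot)$. Let $\F_{ph}$ be the symmetric Fock space over it, with operators $a^\sharp(f)$, Weyl operators $W(f)=e^{a^*(f)-a(f)}$ and Hamiltonian $H_{ph}=\dG(\omega)$. All vacua are denoted by $\Omega$.

\subsection{The total Hamiltonian and the main results}

Let $\F=\F_D\otimes\F_{ph}$ and $H_0=\dG(h)\otimes1+1\otimes H_{ph}$. Fix $\nu\in(\frac12,1)$.

\begin{defi}\label{def}
A photon form factor $w$ is \emph{admissible} if it is $C^3$ on $(0,\infty)$ and
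\begin{equation}\label{adm}
\|w^{(l)}(\omega)\|\le\omega^{\nu-l}(1+\omega)^{-4},\qquad l=0,1,2,3 .
\end{equation}
A fermion form factor $u=((u_j),u_c)$ is admissible if $\omega\mapsto u_c(m+\omega)$ has the same properties and
\begin{equation}\label{adm2}
\sum_j\delta_j^{-2\nu-1}|u_j|^2\le1 .
\end{equation}
The Hamiltonian is
\[
H=H_0+H_I,\qquad H_I=\sum_\alpha\big(g_\alpha M_\alpha+\bar g_\alpha M_\alpha^*\big),\qquad\sum_\alpha|g_\alpha|<\infty .
\]
Each $M_\alpha$ is a product of zero, two or four operators $b^\sharp(u)$ and of at most one operator $a^*(w)$, all with admissible form factors.
\end{defi}

\begin{rema}
This covers the interaction $g_1H_I^{(1)}+g_2H_I^{(2)}$ of \cite{BDG}, for all real $g_1,g_2$, when the kernels have the following properties jointly in all variables. They decrease rapidly in the discrete indices. In each fermion energy they are Schwartz functions vanishing for $\omega\le m$. In the photon variable they are $|k|^\mu$, $\mu>-\frac12$, times a Schwartz function of $|k|\ge0$ with values in $\g_{ph}$. Indeed, by nuclearity, such a kernel is an absolutely convergent series of products of bounded families of functions of one variable \cite[Chapters 45, 50, 51]{Tr}. One takes $\nu\le\mu+1$ and notes that $\delta_j^{-1}$ grows polynomially.
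\end{rema}

The operators $a^\sharp(w)(H_0+1)^{-1/2}$ are uniformly bounded for admissible $w$, and hence $H_I(H_0+1)^{-1/2}$ is bounded. So $H$ is self-adjoint on $D(H_0)$, is bounded below, and has the form domain of $H_0$. It commutes with the parity. We write $\Psi_t=e^{-itH}\Psi$, and $\F_{pp}$ for the closed span of the eigenvectors of $H$.

We recall the usual construction of the wave operators \cite{DG,Am,T1}. Let $\mathcal P$ be the $*$-algebra generated by the $W(f)$ and $b^\sharp(f)$, where $f$ is the restriction to $(0,\infty)$, respectively $(m,\infty)$, of a Schwartz function with values in $\g_{ph}$, respectively $\g_c$. Put $A_t=e^{-itH_0}Ae^{itH_0}$. If $A$ is a generator, Lemma~\ref{decay}(i) below gives $\|[H_I,A_t](H_0+1)^{-1/2}\|=O(|t|^{-1-\nu})$. Therefore the strong limits
\[
A^\pm=\lim_{t\to\pm\infty}e^{itH}A_te^{-itH}
\]
exist for all $A\in\mathcal P$ and define $*$-homomorphisms.

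Let $\F_{as}\subset\F$ be the Fock space of the photons and the continuum fermions, and let $H_{as}$ be the restriction of $H_0$ to it. As $|t|\to\infty$, $A_t$ tends weakly to $\la\Omega,A\Omega\ra1$. It follows that
\[
J^\pm(\varphi\otimes A\Omega)=A^\pm\varphi
\]
defines isometries $J^\pm:\F_{pp}\otimes\F_{as}\to\F$. They intertwine $H\otimes1+1\otimes H_{as}$ with $H$.

Our main results are the following. Neither of them restricts the size of the $g_\alpha$.

\begin{theo}\label{thm1}
Every eigenvalue of $H$ has finite multiplicity, and there is no infinite strictly decreasing sequence of eigenvalues.
\end{theo}

\begin{theo}\label{thm2}
The wave operators $J^+$ and $J^-$ are unitary.
\end{theo}

\begin{corr}
The scattering operator $(J^+)^*J^-$ is unitary. The operator $H$ has no singular continuous spectrum, and it has a ground state.
\end{corr}

\begin{proof}
The operator $H_{as}$ is nonnegative, annihilates $\Omega$, and is absolutely continuous on $\Omega^\perp$. By Theorem~\ref{thm2}, $H$ is therefore absolutely continuous on $\F_{pp}^\perp$, and $\inf\sigma(H)$ is the infimum of its eigenvalues. This infimum is attained by Theorem~\ref{thm1}.
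\end{proof}

\begin{rema}
The condition $\mu>-\frac12$ is optimal. Take $H_I=b_1^*b_1(a^*(w)+a(w))$, with $w$ of order exactly $|k|^{-1/2}$ at $k=0$. On the subspace $b_1^*b_1=1$ the photons have a van Hove Hamiltonian without eigenvalues \cite{De}. The asymptotic fields commute with $b_1^*b_1$, so this subspace is orthogonal to $\Ran J^\pm$.
\end{rema}

\section{Proof of Theorem~\ref{thm1}}

The results of Sections \ref{Sext}--\ref{Slim} are used for both theorems.

\subsection{The extended Fock space}\label{Sext}

We let the energy variable of the continuum quanta range over the whole line:
\[
\kk=L^2(\R;\g_c)\oplus L^2(\R;\g_{ph}).
\]
The Fock space becomes $\F^e=\F\otimes\F'$, where $\F'$ carries the added modes. These evolve freely: $H^e=H\otimes1+1\otimes\dG(\omega)$, and likewise for $H_0^e$. We identify $\Psi\in\F$ with $\Psi\otimes\Omega$. Since $\dG(\omega)$ is absolutely continuous on $\Omega^\perp\subset\F'$, the operators $H^e$ and $H$ have the same eigenvectors.

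We also regard $f\in\kk$ as the function $\check f(y)=(2\pi)^{-1/2}\int e^{i\omega y}f(\omega)\,d\omega$ of a variable $y$. Functions of $y$ and functions of $\omega$ then both act on $\kk$, and $\tau_t=e^{-it\omega}$ is the translation by $t$ in $y$. One may think of $y$ as the time elapsed since a free quantum passed the nucleus.

Fix $\chi\in C_c^\infty((-m,m))$ with $0\le\chi\le1$ and $\chi=1$ near $0$. Put $\chi_\kappa=\chi(\omega/\kappa)$ for $0<\kappa\le1$. The next lemma is proved in the Appendix.

\begin{lem}\label{decay}
Let $v,w\in\kk$ be continuum parts of admissible form factors. Then, uniformly in $v$, $w$ and $\kappa$:
\begin{itemize}
\item[(i)] $\|\check w(y)\|+\|(\chi_\kappa w)\check{\ }(y)\|\le C(1+|y|)^{-1-\nu}$.
\item[(ii)] If $v,w$ are photon form factors and $r\ge1$, then
\[
\int_\R|\la1_{y>r}v,\tau_sw\ra|\,ds+\sup_s|\la1_{y>r}v,\tau_sw\ra|\le Cr^{-2\nu}.
\]
\end{itemize}
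\end{lem}

Below, $q$ is a bounded operator on $\kk$ which respects the two summands. If $f$ lies in one of the summands, $c(f)$ stands for $b(f)$ or $a(f)$. We let $c\Psi$ be the $\kk$-valued vector defined by $\la f,c\Psi\ra=c(f)\Psi$. Thus
\[
\|q\,c\Psi\|^2=\la\Psi,\dG(q^*q)\Psi\ra .
\]
The operator $N=\dG(1_\kk)$ counts the continuum quanta.

Make a list of the continuum parts $w$ of the form factors in all the $M_\alpha$, with repetitions, and give each the weight $\gamma_w=|g_\alpha|$. Add to the list, with positive summable weights, countably many smooth admissible functions with compact support whose span is a form core for $\omega$ on $L^2((m,\infty);\g_c)\oplus L^2((0,\infty);\g_{ph})$. Define
\[
\sigma(q)=\sum_w\gamma_w\|qw\|,\qquad[q]=\int_0^\infty\sigma(q\tau_s)\,ds+\sup_{s\ge0}\sigma(q\tau_s).
\]
We write $[f]$ for $[q]$ when $q=\|f\|^{-1}|f\ra\la f|$; in that case $\|q\,c\Psi\|=\|c(f)\Psi\|$.

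By Lemma~\ref{decay}(i), $\|1_{|y|>r}w\|\le Cr^{-1/2-\nu}$. This is integrable at infinity because $\nu>\frac12$. Hence, for $R\ge1$,
\begin{equation}\label{q1}
[1_{y<R}]<\infty,\qquad\int_0^\infty\sigma(1_{y>R}\tau_{-s})\,ds\le CR^{1/2-\nu}.
\end{equation}
Both bounds hold uniformly in $\kappa$ if a factor $1-\chi_\kappa$ is inserted in front of $\tau_{\pm s}$.

Let $p$ run through finite rank projections increasing to $1_{y<R}$, and let $I$ be a bounded interval. Then
\begin{equation}\label{q2}
[(1-p)1_{y<R}]\to0,\qquad\lim_{\kappa\to0}\Big([1_I(y)\chi_\kappa]+\int_\R\sigma(1_I(y)\chi_\kappa\tau_s)\,ds\Big)=0 .
\end{equation}
This follows from dominated convergence and the precompactness of each set $\{1_{y<R}\tau_sw:s\ge0\}$.

\subsection{Regular states}

\begin{lem}\label{duh}
Let $\Psi\in D(H_0^{1/2})\subset\F$. Suppose that $\Psi\in D(N^{1/2})$, or that $q=q'(1-\chi_\kappa)$. Then for all $t\in\R$
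\[
\big|\,\|q\,c\Psi_t\|-\|q\tau_t\,c\Psi\|\,\big|\le C\|(H_0+1)^{1/2}\Psi\|\,\Big|\int_0^t\sigma(q\tau_s)\,ds\Big| .
\]
\end{lem}

\begin{proof}
Since $H_I$ is even, $[c(f),H_I]=\sum_w\la f,w\ra Y_w$, with $\|Y_w(H_0+1)^{-1/2}\|\le C\gamma_w$. If $f$ vanishes near $\omega=0$, Duhamel's formula gives
\[
c(f)\Psi_t=e^{-itH}c(\tau_{-t}f)\Psi-i\int_0^te^{-isH}\sum_w\la f,\tau_sw\ra Y_w\Psi_{t-s}\,ds .
\]
By conservation of energy, $\|Y_w\Psi_{t-s}\|\le C\gamma_w\|(H_0+1)^{1/2}\Psi\|$. Take $f=q^*e_i$, with $(e_i)$ an orthonormal basis, and apply Minkowski's inequality in $i$. This proves the claim for $q=q'(1-\chi_\kappa)$. If $\Psi\in D(N^{1/2})$, the choice $q'=1$ and the limit $\kappa\to0$ show that $\Psi_t\in D(N^{1/2})$. We may then let $\kappa\to0$ for any $q'$.
\end{proof}

We call $\Psi\in\F$ \emph{$K$-regular} if $\Psi\in D(N^{1/2})$,
\[
\|(H_0+1)^{1/2}\Psi\|\le K,\qquad\text{and}\qquad\|q\,c\Psi\|\le K[q]\quad\text{for all }q .
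\]
Since $[q\tau_t]\le[q]$ for $t\ge0$, Lemma~\ref{duh} shows that $\Psi_t$ is then $CK$-regular for all $t\ge0$.

Let $\mathcal D$ be the span of the vectors obtained from $\Omega$ by finitely many operators $b_j^*$ and $c^*(w)$, with $w$ among the functions added to the list. It is a form core for $H$. Its elements satisfy $\|q\,c\Psi\|\le C_\Psi\sigma(q)$, so they are regular.

\begin{lem}\label{reg}
Let $1\le R<R'$.
\begin{itemize}
\item[(i)] The normalized eigenvectors $\varphi$ with eigenvalue at most $\Lambda$ are $K_\Lambda$-regular, and $\|1_{y>R}\,c\varphi\|\le C_\Lambda R^{1/2-\nu}$.
\item[(ii)] If $\Psi$ is $K$-regular, then
\[
\limsup_{T\to\infty}\frac1T\int_0^T\|1_{R<y<R'}\,c\Psi_t\|^2\,dt\le CK^2R^{1-2\nu}.
\]
\end{itemize}
\end{lem}

\begin{proof}
(i) The vector $(1-\chi_\kappa)c\varphi$ has finite norm because $\varphi$ has finite energy. Apply Lemma~\ref{duh} with $q=1_{y>R}(1-\chi_\kappa)$ and let $t\to-\infty$. Since $1_{y>R}\tau_t\to0$ strongly, \eqref{q1} gives $\|q\,c\varphi\|\le C_\Lambda R^{1/2-\nu}$. In the same way, letting $t\to+\infty$, we get $\|1_{y<1}(1-\chi_\kappa)c\varphi\|\le C_\Lambda$. As $\kappa\to0$ we obtain $\varphi\in D(N^{1/2})$ and the stated bound.

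Now let $[q]<\infty$. Then $\sigma(q\tau_{t_i})\to0$ along some sequence $t_i\to\infty$. Since the list is total in the original one-particle space, $\|q\tau_{t_i}c\varphi\|\to0$. Lemma~\ref{duh} then gives $\|q\,c\varphi\|\le K_\Lambda[q]$.

(ii) Let $I=(R,R')$ and $q=1_I(y)(1-\chi_\kappa)$. Write $o_\kappa$ for quantities which tend to $0$ with $\kappa$, uniformly in $t$ and $T$. By regularity and \eqref{q2}, $\|1_I\,c\Psi_t\|\le\|q\,c\Psi_t\|+o_\kappa$. Apply Lemma~\ref{duh} to $q\tau_{t-T}$ between the times $t$ and $T$. With \eqref{q1} and \eqref{q2} it gives
\[
\|q\,c\Psi_t\|\le\|q\tau_{t-T}\,c\Psi_T\|+CKR^{1/2-\nu}+o_\kappa,\qquad0\le t\le T .
\]
The translates of $I$ cover each point for a time $|I|$. Hence
\[
\int_0^T\|q\tau_{t-T}\,c\Psi_T\|^2\,dt\le|I|\,\|(1-\chi_\kappa)c\Psi_T\|^2\le C|I|K^2/\kappa .
\]
Divide by $T$, let $T\to\infty$, and then let $\kappa\to0$.
\end{proof}

\subsection{Decoupling of the outgoing quanta}

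For $R\ge1$ and $n\in\N\cup\{\infty\}$ we divide the one-particle modes into three groups:
\begin{itemize}
\item the \emph{inner modes}: the levels $j\le n$ and the functions supported in $y<R$;
\item the \emph{high levels} $j>n$;
\item the \emph{outer modes}: the functions supported in $y>R$.
\end{itemize}
Let $\A_{R,n}$ and $\A_R^{\rm out}$ be the von Neumann algebras generated by the fields of the inner and of the outer modes. Each is isomorphic to the algebra of all bounded operators on the corresponding Fock space. Even operators of one group commute with all operators of the other groups. Let $N_n$ count the electrons in high levels. Let $\Gh$ and $\Go$ be the projections onto the states with no quanta in high levels, respectively in outer modes.

The propagator $U(t)=e^{itH_0^e}e^{-itH^e}$ is generated by $H_I(t)$, which is $H_I$ with all form factors evolved freely for the time $-t$. Let $H_I^{R,n}(t)$ be obtained from $H_I(t)$ by projecting every form factor onto the inner modes, and let $U_{R,n}(t)$ be its propagator. These generators are bounded by $C(N_{ph}+1)^{1/2}$, where $N_{ph}$ is the photon number, and change $N_{ph}$ by at most one. So the Dyson series converge on vectors with finitely many photons. They show that $U_{R,n}(t)$ is an even unitary element of $\A_{R,n}$, and that $U_{R,n}(t)\to U(t)$ strongly as $R,n\to\infty$.

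\begin{lem}\label{cut}
If $\Psi$ is $K$-regular and $t\ge0$, then, with $\delta_{\infty}=0$,
\begin{align}
\|(H_I(t)-H_I^{R,n}(t))U(t)\Psi\|&\le CK\big((R+t)^{-1/2-\nu}+\delta_{n+1}\big),\label{cut1}\\
\|(U(t)-U_{R,n}(t))\Psi\|&\le CK\big(R^{1/2-\nu}+t\,\delta_{n+1}\big).\label{cut2}
\end{align}
In the first bound, $(R+t)^{-1/2-\nu}$ may be read as the larger quantity $(R+t)^{-\min(2\nu,\,1/2+\nu)}$; the two coincide because $\nu>\frac12$.
\end{lem}

\begin{proof}
Put $r=R+t$. After conjugation by $e^{itH_0^e}$, we must estimate the effect on $\Psi_t$ of cutting all form factors of $H_I$ to $y<r$ and $j\le n$. Write a monomial as $Fa^\sharp(w)$, with $F$ the product of its Fermi fields, and let $\tilde F$ be the truncation of $F$. The error is
\[
(F-\tilde F)\,a^\sharp(w)\Psi_t+\tilde F\,a^\sharp(1_{y>r}w)\Psi_t .
\]
By Lemma~\ref{decay}(i) and \eqref{adm2}, $\|F-\tilde F\|\le C(r^{-1/2-\nu}+\delta_{n+1})$. Moreover $\|a^\sharp(w)\Psi_t\|\le CK$. By the regularity of $\Psi_t$ and Lemma~\ref{decay}(ii),
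\[
\|a^\sharp(1_{y>r}w)\Psi_t\|\le CK[1_{y>r}w]+\|1_{y>r}w\|\,\|\Psi\|\le CK\big(r^{-2\nu}+r^{-1/2-\nu}\big).
\]
Monomials without a photon operator only produce a term $(F-\tilde F)\Psi_t$. Summing over $\alpha$ gives \eqref{cut1}. Duhamel's formula, which applies since $\Psi_t\in D(N^{1/2})$, gives \eqref{cut2}.
\end{proof}

The essential point is that \eqref{cut2} is uniform in $t$ when $n=\infty$.

\subsection{Electrons in high levels}

Let $\beta$ be a $k$-particle vector in the Fock space of the high levels. Let $b^*(\beta)$ be the corresponding product of creation operators, so that $b^*(\beta)\Omega=\beta$. It satisfies $\|b^*(\beta)\Phi\|\le C_k\|\beta\|\,\|(N_D+1)^{k/2}\Phi\|$. Put
\[
\hat\beta=b^*(\beta)\Gh,\qquad\text{so that}\qquad\|\hat\beta\|=\|\beta\| .
\]
For $k=0$, $\beta$ is a number. We show in the Appendix that every eigenvector $\varphi$ satisfies
\begin{equation}\label{mom}
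N_D^p(H_0+1)\varphi\in\F\qquad\text{for all }p .
\end{equation}

\begin{lem}\label{high}
Fix $k$ and an eigenvector $\varphi$ with eigenvalue $e$. Then $\hat\beta\varphi$ is $C\|\beta\|$-regular, with $C$ independent of $n$. If $k\ge1$, then
\[
\|1_{[e+km,\infty)}(H)\,\hat\beta\varphi\|\le\varepsilon_n\|\beta\|,\qquad\text{where }\varepsilon_n\to0\text{ as }n\to\infty .
\]
\end{lem}

\begin{proof}
The operator $\hat\beta$ commutes or anticommutes with every $c(f)$, and it raises the free energy by at most $km$. This proves regularity.

By \eqref{mom}, $\|(N_D+1)^{k/2}(1-\Gh)\varphi\|\to0$. So we may replace $\hat\beta\varphi$ by $L\beta:=b^*(\beta)\varphi$, which lies in $D(H)$ by \eqref{mom}. Let $D$ be the operator $\dG(\delta)$ on the $k$-particle space of the high levels. It is positive and injective, and $\|D\|\le k\delta_{n+1}$. With $\lambda=e+km$ we have
\begin{equation}\label{syl}
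(H-\lambda)L\beta+LD\beta=[H_I,b^*(\beta)]\varphi .
\end{equation}
The commutator is a sum of terms in which one factor $b(u)$ of a monomial is replaced by $\pm b^*(b(u)\beta)$. Put $\theta=\nu+\frac12>1$. By \eqref{adm2},
\[
\|b(u)\beta\|\le\|\dG(\delta^{2\theta})^{1/2}\beta\|\le\|D^\theta\beta\| .
\]
Hence, by \eqref{mom}, the right side of \eqref{syl} has norm at most $C\|D^\theta\beta\|$.

Let $P=1_{[\lambda,\infty)}(H)$. The function $t\mapsto e^{-t(H-\lambda)}PLe^{-tD}\beta$ tends to $0$ as $t\to\infty$. By \eqref{syl} its derivative has norm at most $C\|D^\theta e^{-tD}\beta\|$. Therefore
\[
\|PL\beta\|\le C\|\beta\|\int_0^\infty\min\big(\|D\|^\theta,t^{-\theta}\big)\,dt\le C\|D\|^{\theta-1}\|\beta\| .\qedhere
\]
\end{proof}

\subsection{Limit states}\label{Slim}

Fix a free ultrafilter on $\N$. A \emph{stationary family} consists of unit vectors $\Psi_s$ of definite parity and a mean over $s$, of one of the following two kinds.
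\begin{itemize}
\item[(a)] $\Psi_s=e^{-isH}\Psi$ for $s\ge0$, with $\Psi$ regular. The mean is the limit of $T^{-1}\int_0^Tds$ along the ultrafilter.
\item[(b)] $\Psi_s$, $s\in\N$, are eigenvectors with bounded eigenvalues. The mean is the limit along the ultrafilter.
\end{itemize}
We write $\mm(X)$ for the mean of $\la\Psi_s,X\Psi_s\ra$. In both cases $\mm$ is invariant under the dynamics, and the $\Psi_s$ are $K$-regular for a common $K$. By Lemma~\ref{reg},
\begin{equation}\label{shell}
\mm\big(\dG(1_{R<y<R'})\big)\le CR^{1-2\nu}\qquad\text{for all }R'>R .
\end{equation}

Let $\varphi$ be a normalized eigenvector of definite parity. The vector $\Gh\Go\varphi$ lies in the Fock space of the inner modes and tends to $\varphi$ as $R,n\to\infty$. Let $P_\varphi\in\A_{R,n}$ correspond to the rank one projection onto it. Then $P_\varphi$ is even, and $P_\varphi\to|\varphi\ra\la\varphi|$ strongly. Put
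\[
\Pi(\varphi,k)=P_\varphi\,1_{N_n=k}.
\]
This projection says that the inner modes are in the state $\varphi$ and that $k$ electrons are in high levels. It says nothing about the outer modes. For large $R$ and $n$,
\begin{equation}\label{range}
\Ran\big(\Pi(\varphi,k)\Go\big)=\{\hat\beta\,\Go\varphi\},\qquad\|\beta\|\le2\|\hat\beta\,\Go\varphi\|,
\end{equation}
where $\beta$ runs over the $k$-particle vectors.

\begin{prop}\label{lim}
For every stationary family there are at most countably many triples $(\varphi_i,k_i,p_i)$ with the following properties. Each $\varphi_i$ is a normalized eigenvector of definite parity, with eigenvalue $e_i$. Each $k_i\ge0$ is an integer, and $\varphi_i\perp\varphi_j$ if $i\ne j$ and $k_i=k_j$. Moreover $p_i>0$, $\sum_ip_i=1$, and
\begin{equation}\label{weights}
\lim_{R,n\to\infty}\mm\big(\Pi(\varphi_i,k_i)\big)=p_i,\qquad\sum_ip_i(e_i+k_im)\le\mm(H).
\end{equation}
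\end{prop}

\begin{proof}
Let $\A$ be the union of the $\A_{R,n}$ with $n$ finite. It is weakly dense in $B(\F^e)$. The numbers $\mm(N_n)$ are finite and nonincreasing, so
\[
\eta_n:=\sup_{n'\ge n}\mm(N_n-N_{n'})\to0 .
\]

\emph{Step 1: on $\A$, $\mm$ is given by a density matrix $\rho$.} Let $\varepsilon>0$. Choose $n_0$ and $R_0$ large, and then a finite rank projection $p\le1_{y<R_0}$. Let $\mathfrak p$ be the span of $\Ran p$ and of the levels $j\le n_0$. By \eqref{shell}, \eqref{q2} and regularity, we can arrange that for all $R\ge R_0$ and $n\ge n_0$ the mean number of quanta in inner modes orthogonal to $\mathfrak p$ is at most $\varepsilon$. The mean number of quanta in $\mathfrak p$ is finite.

By Markov's inequality there is therefore a finite-dimensional subspace $\mathcal E$ of the Fock space over $\mathfrak p$, independent of $R$ and $n$, such that the corresponding projection $G\in\A_{R,n}$ satisfies $\mm(G)\ge1-2\varepsilon$. For $X\in\A_{R,n}$ we then have
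\[
|\mm(X)-\mm(GXG)|\le3\sqrt\varepsilon\,\|X\| .
\]
Also $\mm(GXG)=\Tr\rho^{R,n}X$, for a positive operator $\rho^{R,n}$ on $\mathcal E\subset\F^e$ of trace at most one. Any limit point $\rho_\varepsilon$ of these operators approximates $\mm$ on $\A$ within $3\sqrt\varepsilon$. By Kaplansky's density theorem, $\rho_\varepsilon$ is Cauchy in trace norm as $\varepsilon\to0$. Its limit is $\rho$.

\emph{Step 2: splitting according to $k$.} For $n'\ge n$ we have $|1_{N_n=k}-1_{N_{n'}=k}|\le N_n-N_{n'}$. Hence $\lim_n\mm(X1_{N_n=k})$ exists for $X\in\A$. It is a positive functional dominated by $\rho$, so it is given by a positive trace class operator $\rho_k$. Moreover
\begin{equation}\label{rhok}
|\mm(X1_{N_n=k})-\Tr\rho_kX|\le\eta_n\|X\|,\qquad X\in\A_{R,n}.
\end{equation}
Since $\mm(N_n)$ is bounded, $\sum_k\rho_k=\rho$ and $\sum_kk\Tr\rho_k\le\lim_n\mm(N_n)$. Each $\rho_k$ is even, because the $\Psi_s$ have definite parity.

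\emph{Step 3: $\rho_k$ commutes with the dynamics.} Fix $X\in\A$ and $t>0$. The free Heisenberg evolution moves supports towards smaller $y$. So for large $R$ and $n$,
\[
X_{R,n}:=U_{R,n}(t)^*e^{itH_0^e}Xe^{-itH_0^e}U_{R,n}(t)\in\A_{R,n}.
\]
The operator $N_n$ commutes with $H_0^e$ and with $U_{R,n}(t)$. The invariance of $\mm$ and \eqref{cut2} give
\[
\mm(X1_{N_n=k})-\mm(X_{R,n}1_{N_n=k})\to0\qquad\text{as }R,n\to\infty .
\]
Since $X_{R,n}\to e^{itH^e}Xe^{-itH^e}$ strongly, \eqref{rhok} yields $\Tr\rho_kX=\Tr\rho_ke^{itH^e}Xe^{-itH^e}$.

Thus $\rho_k$ commutes with $e^{itH^e}$ and with the parity. Its eigenspaces with nonzero eigenvalue are finite-dimensional, so they are spanned by eigenvectors of $H^e$, that is, of $H$. We obtain $\rho_k=\sum_{i:k_i=k}p_i|\varphi_i\ra\la\varphi_i|$. The first relation in \eqref{weights} follows from \eqref{rhok} with $X=P_{\varphi_i}$.

\emph{Step 4: the energy.} By monotone convergence, $\Tr\rho X\le\mm(X)$ for every positive self-adjoint $X$ affiliated with some $\A_{R,n}$. In particular $\Tr\rho N<\infty$, by \eqref{q1} and \eqref{shell}.

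If $f$ is a Schwartz function, then $[1_{y>R}f]\to0$ as $R\to\infty$, by Lemma~\ref{decay}(i). Hence $c(1_{y<R}f)\Psi_s\to c(f)\Psi_s$ uniformly in $s$, and
\[
\Tr\rho\,c^*(f)c(f)\le\mm\big(c^*(f)c(f)\big).
\]
On $\F$, the continuum part of $H_0$ equals $\sum_lc^*(\omega^{1/2}f_l)c(\omega^{1/2}f_l)$, where $(f_l)$ is an orthonormal basis of smooth functions with compact support in the open half-lines. Its expectation in $\rho$ is therefore at most its mean.

The discrete part of $H_0$ dominates $\sum_{j\le n}E_jb_j^*b_j+E_{n+1}N_n$. Letting $n\to\infty$ and using Step 2, we get
\[
\Tr\rho H_0+m\sum_kk\Tr\rho_k\le\mm(H_0).
\]
Finally, $\mm(H_I^{R,n}(0))=\Tr\rho H_I^{R,n}(0)$, as one sees by cutting off the number of inner quanta. Let $R,n\to\infty$, using \eqref{cut1} on the left and $\Tr\rho N<\infty$ on the right. This gives $\mm(H_I)=\Tr\rho H_I$. The second relation in \eqref{weights} follows.
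\end{proof}

\subsection{Conclusion of the proof of Theorem~\ref{thm1}}

Suppose that the theorem is false. Then there is an orthonormal sequence $(\Psi_s)$ of eigenvectors of definite parity whose eigenvalues are nonincreasing, with a finite limit $\lambda$. It is a stationary family with $\mm(H)=\lambda$. By \eqref{weights}, one of its triples $(\varphi,k,p)$ satisfies $e+km\le\lambda$.

By \eqref{range}, $\Pi(\varphi,k)\Go\Psi_s=\hat\beta_s\Go\varphi$ with $\|\beta_s\|\le2$. By Lemma~\ref{reg}(i), both $(1-\Go)\Psi_s$ and $(1-\Go)\varphi$ have norm $O(R^{1/2-\nu})$. Hence
\[
\la\Psi_s,\Pi(\varphi,k)\Psi_s\ra=\la\Psi_s,\hat\beta_s\varphi\ra+O(R^{1/2-\nu}).
\]
If $k\ge1$, the first term on the right is at most $2\varepsilon_n$ in modulus. This follows from Lemma~\ref{high}, because the eigenvalue of $\Psi_s$ is at least $e+km$. If $k=0$, it is at most $2|\la\Psi_s,\Gh\varphi\ra|$, which tends to $0$ as $s\to\infty$. In both cases \eqref{weights} gives $p=0$, a contradiction.\qed

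\section{Proof of Theorem~\ref{thm2}}

We treat $J^+$. The proof for $J^-$ is obtained by changing $t$ and $y$ into $-t$ and $-y$. Let $Q$ be the projection onto $\Ran J^+$. It commutes with $H$ and with the parity. We shall deduce Theorem~\ref{thm2} from the following result.

\begin{theo}\label{thm3}
Let $\lambda\in\R$ be such that $\Ran1_{(-\infty,\lambda)}(H)\subset\Ran J^+$. Let $\Psi$ be a regular unit vector of definite parity, and let $(\varphi_i,k_i,p_i)$ be the triples of the family $e^{-isH}\Psi$. Then
\[
\sum_{i:\ e_i+k_im\le\lambda}p_i\le\|Q\Psi\| .
\]
\end{theo}

Suppose that $Q\ne1$, and let $\lambda$ be the infimum of the spectrum of $H$ on $\Ran(1-Q)$. It satisfies the hypothesis of Theorem~\ref{thm3}. Consider the numbers $e+km$, with $e$ an eigenvalue and $k\ge0$ an integer. Only finitely many $k$ give values below $\lambda+1$. So by Theorem~\ref{thm1} there is $\eta>0$ such that none of these numbers lies in $(\lambda,\lambda+\eta)$.

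Choose a unit vector in $\Ran(1-Q)$, of definite parity and with spectral support in $[\lambda,\lambda+\eta/4]$. Approximate it in the form norm by elements of $\mathcal D$. For every $\varepsilon>0$ we find in this way a regular unit vector $\Psi$ of definite parity with
\[
\|Q\Psi\|\le\varepsilon,\qquad\la\Psi,H\Psi\ra\le\lambda+\eta/2 .
\]
By Theorem~\ref{thm3}, the triples with $e_i+k_im\ge\lambda+\eta$ have total weight at least $1-\varepsilon$. Now \eqref{weights} gives
\[
(1-\varepsilon)(\lambda+\eta)+\varepsilon\inf\sigma(H)\le\lambda+\eta/2 .
\]
This is false for small $\varepsilon$. Hence $Q=1$, which is Theorem~\ref{thm2}.

It remains to prove Theorem~\ref{thm3}.

\subsection{Operators of the outer modes}

We also write $Q$ for $Q\otimes1$ on $\F^e$. Let $A$ be a polynomial in Weyl operators and Fermi fields with Schwartz test functions in $\kk$. Since the added modes are free, $U(t)^*AU(t)$ converges strongly as $t\to\infty$ to an operator $A^+$. As before, $\varphi\otimes A\Omega\mapsto A^+\varphi$ is isometric. The vectors $A^+\varphi$, with $\varphi$ an eigenvector, span a dense subspace of $\Ran J^+\otimes\F'$.

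\begin{lem}\label{outer}
If $B\in\A_R^{\rm out}$ and $\Phi\in\Ran J^+$, then $(1-Q)U(t)^*BU(t)\Phi\to0$ as $t\to\infty$.
\end{lem}

\begin{proof}
We may assume that $B$ has definite parity. By density we may take $\Phi=(A_1A_2)^+\varphi$. Here $\varphi$ is an eigenvector, and $A_1$, $A_2$ are monomials whose test functions are smooth with compact support in $y<R$ and in $y>R$ respectively. As $t\to\infty$,
\[
BU(t)\Phi=\pm A_1BA_2U(t)\varphi+o(1).
\]
By Lemma~\ref{reg}(i),
\[
\|(1-\Go)U(t)\varphi\|\le\|1_{y>R+t}\,c\varphi\|\to0 .
\]
The vacuum is cyclic for the polynomials in the outer fields. So, given $\varepsilon>0$, there is such a polynomial $A_3$, with smooth compactly supported test functions, for which $\|(BA_2-A_3)\Go\|\le\varepsilon$. For large $t$, the vector $U(t)^*BU(t)\Phi$ is then within $(\|A_1\|+1)\varepsilon$ of $\pm(A_1A_3)^+\varphi$. The latter is annihilated by $1-Q$.
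\end{proof}

\subsection{Proof of Theorem~\ref{thm3}}

Let $I$ be a finite set of indices $i$ with $e_i+k_im\le\lambda$, and put $\Pi_i=\Pi(\varphi_i,k_i)$. In this proof $o(1)$ denotes a quantity which tends to $0$ as $R,n\to\infty$, uniformly in the times $s,t\ge0$. Fix $s$ and set
\[
\Xi=\sum_{i\in I}\Pi_i\Psi_s .
\]
Since $\|\Pi_i\Pi_j\|=o(1)$ for $i\ne j$, we have $\|\Xi\|\le1+o(1)$.

Choose an orthonormal basis $(\xi_l)$ of the Fock space of the outer modes. Let $B_l\in\A_R^{\rm out}$ correspond to $|\xi_l\ra\la\Omega|$. Then $\sum_lB_lB_l^*=1$ and $B_l^*B_{l'}=\delta_{ll'}\Go$. In particular, for any vectors $\Phi_l$,
\begin{equation}\label{orth}
\Big\|\sum_lB_l\Phi_l\Big\|^2\le\sum_l\|\Phi_l\|^2 .
\end{equation}
The $\Pi_i$ commute with the $B_l$. Apply \eqref{range} to $B_l^*\Pi_i\Psi_s$ and use $B_l\Go=B_l$. We obtain
\[
\Xi=\sum_lB_l\sum_{i\in I}\hat\beta_{il}\varphi_i,\qquad\sum_l\|\beta_{il}\|^2\le4 .
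\]

Define
\[
\Phi_{il}=\beta_{il}\varphi_i\quad\text{if }k_i=0,\qquad\Phi_{il}=1_{(-\infty,\lambda)}(H)\hat\beta_{il}\varphi_i\quad\text{if }k_i\ge1 .
\]
These vectors belong to $\Ran J^+$. They satisfy
\[
\|\hat\beta_{il}\varphi_i-\Phi_{il}\|\le o(1)\|\beta_{il}\| .
\]
For $k_i=0$ this holds because $\Gh\varphi_i\to\varphi_i$. For $k_i\ge1$ it follows from Lemma~\ref{high} and $e_i+k_im\le\lambda$.

Now let $V(t)=U_{R,\infty}(t)$, which commutes with the $B_l$. The vectors $\Psi_s$ are uniformly regular, and $\hat\beta_{il}\varphi_i$ is $C\|\beta_{il}\|$-regular by Lemma~\ref{high}. Hence \eqref{cut2} and \eqref{orth} give
\[
V(t)\Psi_s=U(t)\Psi_s+o(1),\qquad V(t)\Xi=U(t)\Theta_t+o(1),
\]
where
\[
\Theta_t=\sum_l\sum_{i\in I}U(t)^*B_lU(t)\Phi_{il}.
\]
Since $U(t)$ and $V(t)$ are unitary, it follows that
\[
\la\Psi_s,\Xi\ra=\la\Psi_s,\Theta_t\ra+o(1),\qquad\|\Theta_t\|\le1+o(1).
\]

By \eqref{orth}, the series defining $\Theta_t$ converges uniformly in $t$. So Lemma~\ref{outer} shows that $(1-Q)\Theta_t\to0$ as $t\to\infty$. Since $\|Q\Psi_s\|=\|Q\Psi\|$, we conclude that
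\[
\sum_{i\in I}\la\Psi_s,\Pi_i\Psi_s\ra=\la\Psi_s,\Xi\ra\le\|Q\Psi\|+o(1).
\]
Take the mean over $s$ and let $R,n\to\infty$. By \eqref{weights}, $\sum_{i\in I}p_i\le\|Q\Psi\|$. As $I$ was arbitrary, Theorem~\ref{thm3} is proved.\qed

\section{Appendix}

\subsection{Proof of Lemma~\ref{decay}}

(i) For a fermion form factor, $\chi_\kappa w=0$, and the shift by $m$ only multiplies $\check w$ by a phase. For a photon form factor, $\chi_\kappa w$ satisfies \eqref{adm} up to a constant independent of $\kappa$. So it suffices to consider a function $w$ obeying \eqref{adm}.

The bound is clear for $|y|\le1$. For $|y|>1$ write
\[
w=\chi(|y|\omega)w+(1-\chi(|y|\omega))w .
\]
The first term has $L^1$ norm $O(|y|^{-1-\nu})$. The third derivative of the second term has $L^1$ norm $O(|y|^{2-\nu})$. Three integrations by parts give (i). The same argument, applied to $\omega w$, gives
\begin{equation}\label{der}
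\|\check w'(y)\|\le C(1+|y|)^{-2-\nu}.
\end{equation}

(ii) Let $f=1_{y>r}\check v$. By (i) and \eqref{der}, $\|f\|_{L^1}\le Cr^{-\nu}$, while the supremum and the total variation of $f$ are at most $Cr^{-1-\nu}$. The supremum in (ii) is therefore at most $Cr^{-1-\nu}\le Cr^{-2\nu}$.

Since $w(0)=0$, the function $\check w$ has integral zero. Thus
\[
\la f,\tau_sw\ra=\int\la f(s+z)-f(s),\check w(z)\ra\,dz .
\]
Integrating the modulus over $s$, we get the bound
\[
C\int(1+|z|)^{-1-\nu}\min\big(|z|\,r^{-1-\nu},\,r^{-\nu}\big)\,dz\le Cr^{-2\nu}.\qed
\]

\subsection{Proof of \eqref{mom}}

Let $H\varphi=e\varphi$ and $f=\min(N_D+1,\Lambda)^p$. The interaction is a sum of terms which change $N_D$ by a fixed integer between $-4$ and $4$, each of them bounded relative to $(H_0+1)^{1/2}$. Therefore $fH_I=\tilde Hf$, where $\tilde H(H_0+1)^{-1/2}$ is bounded uniformly in $\Lambda$.

From $H_0f\varphi=ef\varphi-\tilde Hf\varphi$ we obtain
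\[
\|(H_0+1)f\varphi\|\le C_p\|f\varphi\| .
\]
Since $H_0\ge E_1N_D$ and these operators commute, $\|N_Df\varphi\|\le C_p'\|f\varphi\|$. Hence $\|1_{N_D>2C_p'}f\varphi\|\le\frac12\|f\varphi\|$, and so
\[
\|f\varphi\|\le2\|1_{N_D\le2C_p'}f\varphi\|\le2(2C_p'+1)^p\|\varphi\| .
\]
Letting $\Lambda\to\infty$ gives \eqref{mom}.\qed

\end{document}
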